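\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\epsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Stable blow up for a viscous Boussinesq system]{Stable finite time blow up for the Boussinesq system with slightly supercritical viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The 2D Boussinesq system with viscosity $(-\Delta)^{\alpha/2}$ and no thermal diffusion is globally regular at the critical exponent $\alpha=1$. We prove that on the half-plane this exponent is sharp: for all $\alpha<1$ close to $1$, there is an open set of smooth, compactly supported data whose solutions blow up in finite time. There is no external force, no symmetry is imposed, and both the Biot-Savart law and the buoyancy term are exact. The mechanism is the hyperbolic boundary flow of the Hou-Luo scenario. The proof uses no computer assistance. It rests on a monotonicity structure related to the one that Kiselev and Yang found in a 1D model with a sign changing kernel.
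\end{abstract}
\maketitle

\section{Introduction}

We study the 2D Boussinesq system with fractional viscosity,
\begin{align}
\partial_t\omega&+u\cdot\nabla\omega+\Lambda^\alpha\omega=\partial_1\rho, \label{B1}\\
\partial_t\rho&+u\cdot\nabla\rho=0, \label{B2}\\
u&=\nabla^\perp(-\Delta)^{-1}\omega,\qquad \nabla^\perp=(-\partial_2,\partial_1), \label{B3}
\end{align}
on the half-plane $\HH=\{x_2>0\}$. Here $\Delta$ is the Dirichlet Laplacian and $\Lambda=(-\Delta)^{1/2}$, so that $\partial\HH$ is a free slip wall. Equivalently, we extend $\omega,\rho,u_2$ oddly and $u_1$ evenly in $x_2$, and solve \eqref{B2} together with
\begin{equation}\label{mom}
\partial_tu+u\cdot\nabla u+\Lambda^\alpha u+\nabla\Pi=-\rho e_2,\qquad \nabla\cdot u=0\quad\text{on }\R^2 .
\end{equation}
The density need not vanish on the wall.

On the plane, smooth solutions are global for $\alpha=2$ \cite{Chae,HouLi}. Hmidi, Keraani and Rousset \cite{HKR} proved the same in the critical case $\alpha=1$. For $\alpha<1$, global regularity for large data is known only when thermal diffusion is added; see \cite{SWXY,LWXY} for recent results. The threshold $\alpha=1$ also appears when inertia is neglected \cite{Cobb}.

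For inviscid flows, Luo and Hou \cite{LuoHou} discovered numerically a singularity at a hyperbolic point on the boundary. Their scenario was first analyzed through models \cite{CKY,CHKLSY,HORY,KT} with a simplified Biot-Savart law, often with $\rho/x_1$ in place of $\partial_1\rho$. Kiselev and Yang \cite{KY} proved blow up in a 1D model whose kernel changes sign. Their stated aim was to build tools for the true Biot-Savart law, in which part of the fluid always works against the singularity.

Much has been proved since. Following Elgindi's $C^{1,\beta}$ singularities \cite{Elgindi}, Chen and Hou \cite{ChenHou} established the inviscid Hou-Luo blow up for smooth data. Their proof is computer assisted and gives stability within a symmetry class. In 2026, cascade constructions going back to C\'ordoba and Mart\'inez-Zoroa produced smooth singularities without a boundary. These include the forced inviscid Boussinesq system \cite{AB}, the unforced 3D Euler equation \cite{OE}, and the unforced inviscid Boussinesq system (\cite{CHX} and \cite[Theorem 1.4]{SWZ}). The data in these works are tuned on infinitely many scales. For viscous flows, the results \cite{CMZ,ONS} use an external force.

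In this paper we prove blow up for the unforced viscous system \eqref{B1}--\eqref{B3}, for exponents reaching up to the critical one. The blow up survives all small smooth perturbations of the data. To our knowledge, blow up for this system was not known for any $\alpha>0$.

Let $\cX$ be the space of pairs $(\omega_0,\rho_0)\in C_c^\infty(\overline\HH)^2$ with $\omega_0=0$ on $\partial\HH$, with the norm
\[
\|(\omega_0,\rho_0)\|_\cX=\|u_0\|_{L^2}+\|\omega_0\|_{L^4\cap L^\infty}+\|\rho_0\|_{W^{1,1}\cap C^2}.
\]
Norms involving derivatives of $\rho$ are always taken over $\HH$. Put $\cY=H^1(\R^2)\cap C^{1,1/2}(\R^2)$. We call a solution \emph{regular} on $[0,T]$ if $u\in C([0,T];L^2)\cap L^\infty(0,T;\cY)$, \eqref{mom} holds in distributions, and $\rho$ is constant along the particle trajectories $\Phi(\cdot,t)$ of $u$.

\begin{theorem}\label{local}
Let $19/20\le\alpha\le1$. Every $(\omega_0,\rho_0)\in\cX$ generates a unique regular solution on a maximal time interval $[0,T^*)$. If $\alpha=1$, then $T^*=\infty$.
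\end{theorem}

\emph{Remark.} The last assertion adapts \cite{HKR} to the half-plane. We include it so that regularity and blow up are compared in the same setting. Our main result is the following.

\begin{theorem}\label{main}
There is $\alpha_0<1$ with the following property. Let $\alpha_0<\alpha<1$, $0<\gamma<1-\alpha$, and $A,\eta>0$. Then there exists $\phi\in C_c^\infty(\overline\HH)$ with $\|\phi\|_{C^\gamma(\HH)}<\eta$ such that, whenever $\|(\omega_0,\rho_0)\|_\cX\le A$, the solution of \eqref{B1}--\eqref{B3} with data $(\omega_0,\rho_0+\phi)$ has $T^*<\eta$, and
\begin{equation}\label{three}
\int_0^{T^*}\|\omega\|_{L^\infty}dt=\int_0^{T^*}\|\partial_1\rho\|_{L^\infty}dt=\int_0^{T^*}\|\nabla u\|_{L^\infty}dt=\infty .
\end{equation}
\end{theorem}

\emph{Remarks.} 1. Thus the blow up set contains balls of $\cX$ of arbitrarily large radius. Every datum can be moved into the interior of this set by a $C^\gamma$ small change of the density. The initial velocity is arbitrary, and may be zero.

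2. The scaling $(\beta^\alpha\omega,\beta^{2\alpha-1}\rho)(\beta x,\beta^\alpha t)$ with $\beta\to0$ gives blow up data that are arbitrarily small in any given $C^n$ norm.

3. We do not compute $\alpha_0$, and we do not treat $\alpha\le\alpha_0$ or domains without boundary. The proof shows that a regular solution would have to compress a segment of the wall to a point. As in \cite{KY,KRYZ}, it does not exclude that regularity is lost earlier somewhere else.

\medskip
Several ideas are taken from earlier work. The dominance of a hyperbolic flow near a boundary point is due to Kiselev and \v Sver\'ak \cite{KS}. It was turned into blow up for slightly supercritical modified SQG equations in \cite{KRYZ,Zlatos}, and a small exponent plays a similar role in \cite{Elgindi}. The unknown $G$ of Section~\ref{lwp} comes from \cite{HKR,MiaoXue}. From \cite{KY} we take the plan of following the monotone growth of a logarithmic Lagrangian derivative and concluding by a dyadic induction.

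The barriers of \cite{KRYZ,Zlatos} use odd symmetry and the sign of the transported scalar. Here a constant density produces no motion, so the favorable and unfavorable parts of the kernel cancel to leading order at every scale. The main new step is to show that initially vertical material lines stay almost vertical, which gives a sign to what survives the cancellation.

\section{Local well-posedness and continuation criteria}\label{lwp}

Throughout the paper $\eps=1-\alpha\in[0,1/20]$ and $\|\cdot\|_q$ is the $L^q$ norm. Let $\Delta_j$, $j\ge-1$, be the Littlewood-Paley projections on $\R^2$. We use the frequency localized maximum principle \cite{WangZhang}: if $g$ vanishes at infinity, has spectrum in an annulus of size $2^j$, and $|g|$ is maximal at $x_0$, then $\sgn(g(x_0))\Lambda^\alpha g(x_0)\ge c2^{j\alpha}\|g\|_\infty$.

Suppose that $\partial_t\psi+u\cdot\nabla\psi+\Lambda^\alpha\psi=f$ with $\nabla\cdot u=0$ and $\psi$ bounded in $L^2\cap L^\infty$. If $\varphi_j$ is the kernel of $\Delta_j$, then $[\Delta_j,u\cdot\nabla]$ has kernel $\nabla\varphi_j(x-z)\cdot(u(z)-u(x))$. So for $j\ge0$ and $0<\beta\le1$,
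\begin{equation}\label{block}
\begin{split}
\|\Delta_j\psi(t)\|_\infty\le{}& e^{-c2^{j\alpha}t}\|\Delta_j\psi(0)\|_\infty\\
&+C\int_0^te^{-c2^{j\alpha}(t-\tau)}\big(\|\Delta_jf\|_\infty+2^{j(1-\beta)}[u]_\beta\|\psi\|_\infty\big)d\tau,
\end{split}
\end{equation}
where $[u]_\beta$ is the H\"older or Lipschitz seminorm. Note also that $\partial_1\rho$ remains a bounded function after odd reflection.

\begin{proof}[Proof of existence and uniqueness in Theorem~\ref{local}]
Set $u^0=u_0$. Let $\rho^n$ be $\rho_0$ transported by $u^n$, and let $u^{n+1}$ be the divergence free solution, with datum $u_0$, of the linear problem
\[
\partial_tu^{n+1}+u^n\cdot\nabla u^{n+1}+\Lambda^\alpha u^{n+1}+\nabla\Pi=-\rho^ne_2 .
\]
It is obtained by mollifying the drift, the force and the datum, which does not affect the bounds below. Its vorticity solves a transport-diffusion equation with source $\partial_1\rho^n+O(|\nabla u^n||\nabla u^{n+1}|)$. Write $\|\cdot\|$ for the norm of $L^\infty(0,T;\cY)$, $T\le1$. The $L^2$ estimates for velocity and vorticity, \eqref{block} with $\beta=1$, and $2^{j/2}e^{-c2^{j\alpha}t}\le Ct^{-2/3}$ give
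\[
\|u^{n+1}\|\le C\|u_0\|_\cY+CT^{1/3}\big(\|\rho_0\|_{H^1\cap W^{1,\infty}}e^{CT\|u^n\|}+\|u^n\|\,\|u^{n+1}\|\big).
\]
Hence the sequence is bounded for $T$ depending only on $\|u_0\|_\cY+\|\rho_0\|_{H^1\cap W^{1,\infty}}$. Moreover,
\begin{align*}
\tfrac{d}{dt}\|\rho^n-\rho^{n-1}\|_2&\le\|\nabla\rho^{n-1}\|_\infty\|u^n-u^{n-1}\|_2,\\
\tfrac{d}{dt}\|u^{n+1}-u^n\|_2&\le\|\nabla u^n\|_\infty\|u^n-u^{n-1}\|_2+\|\rho^n-\rho^{n-1}\|_2 .
\end{align*}
So the sequence converges in $C([0,T];L^2)$ to a regular solution. The same inequalities give uniqueness.
\end{proof}

We next show that inertia contributes only a Lipschitz field to the velocity. Set
\[
\cR=\Lambda^{-\alpha}\partial_1,\qquad G=\omega-\cR\rho,\qquad v=\nabla^\perp(-\Delta)^{-1}\cR\rho,\qquad w=u-v .
\]

\begin{proposition}\label{inertia}
Suppose that
\begin{equation}\label{size}
\|u_0\|_2+\|\omega_0\|_{L^4\cap L^\infty}+\|\rho_0\|_{W^{1,1}\cap L^\infty}\le A .
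\end{equation}
For each $T<\infty$ there is $K=K(A,T)$ such that, for $0<t<\min(T,T^*)$,
\[
\|u(t)\|_\infty\le K,\qquad \|G(t)\|_\infty+\|\nabla w(t)\|_\infty\le Kt^{-1/10}.
\]
\end{proposition}

\begin{proof}
The $L^q$ norms of $\rho$ are conserved, and $\|u\|_2\le K$ by the energy estimate. Let $q\in\{4,\infty\}$ and $M_q=1+\|G\|_q$. Since $\omega=G+\cR\rho$ and $\cR$ has order $\eps$, we have $\|u\|_{B^{9/10}_{q,\infty}}\le KM_q$. The function $G$ solves
\[
\partial_tG+u\cdot\nabla G+\Lambda^\alpha G=H:=\nabla\cdot\big(\cR(u\rho)-u\cR\rho\big).
\]
Decompose $\cR=\sum_{i\in\mathbb Z}\cR_i$ dyadically and put $H_i=\cR_i(u\rho)-u\cR_i\rho$. Then
\[
\|H_i\|_q\le KM_q\min\big(2^{i(\eps-9/10)},2^{i/2}\big).
\]
For $i\ge0$ this follows by writing $H_i(x)$ as the integral of $(u(z)-u(x))\rho(z)$ against the kernel of $\cR_i$. For $i<0$ it follows from Bernstein's inequality and the $L^2$ bounds. If $j\ge0$ and $i<j-5$, then $\Delta_jH_i=-\Delta_j(u\cR_i\rho)$ involves only frequencies of $u$ comparable to $2^j$, so $\|\Delta_jH_i\|_q\le KM_q2^{-9j/10}\min(2^{i\eps},2^i)$. Summing over $i$, we get
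\begin{equation}\label{comm}
\|\Delta_jH\|_q\le K2^{j/5}M_q,\qquad j\ge-1 .
\end{equation}

Now test the equation with $G^3$; since $u$ is Lipschitz, this is justified by mollification. The elementary inequalities
\[
(a-b)(a^3-b^3)\ge\tfrac34\big(a|a|-b|b|\big)^2,\qquad |a^3-b^3|\le(|a|+|b|)\big|a|a|-b|b|\big|
\]
show that $\int G^3\Lambda^\alpha G\ge c\|G|G|\|^2_{\dot H^{\alpha/2}}$ and $\|G^3\|_{B^{\alpha/2}_{4/3,\infty}}\le C\|G\|_4\|G|G|\|_{H^{\alpha/2}}$. As $\alpha/2>1/5$, \eqref{comm} and Young's inequality yield $\frac{d}{dt}\|G\|_4^4\le K(1+\|G\|_4^4)$. Initially $\|\Delta_j\cR\rho_0\|_1\le K2^{-j\alpha}$ and $\|\Delta_j\cR\rho_0\|_\infty\le K2^{j\eps}$ for $j\ge0$, so $\|G(0)\|_4\le K$ by interpolation. Therefore $\|G\|_4\le K$, and $\|u\|_{C^{1/2}}\le K$.

Let $M(t)=\sum_j\|\Delta_jG\|_\infty$, which is locally bounded for a regular solution. Summing \eqref{block} with $\beta=1/2$, and using \eqref{comm} and $\|\Delta_jG(0)\|_\infty\le K2^{j\eps}$, we find
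\[
M(t)\le Kt^{-1/10}+K\int_0^t(t-\tau)^{-2/3}M(\tau)\,d\tau .
\]
The singular Gronwall inequality gives $M(t)\le Kt^{-1/10}$. Finally, $\|G\|_\infty+\|\nabla w\|_\infty\le C(\|G\|_4+M)$.
\end{proof}

\begin{proposition}\label{BKM}
If $T^*<\infty$, then \eqref{three} holds and $\alpha<1$.
\end{proposition}

\begin{proof}
Suppose $T^*<\infty$ and $\|\nabla\rho\|_\infty$ is bounded on $[0,T^*)$. The support of $\rho$ has constant area, so $\nabla\rho$, and then $\omega$, is bounded in $L^2\cap L^\infty$. Thus $[u]_{9/10}$ is bounded, and \eqref{block} bounds $\omega$ in $C^{1/2}$. The solution can then be continued, a contradiction. So $\|\nabla\rho\|_\infty$ is unbounded.

Let $Q=\sup_{j\ge0}\|\Delta_j\cR\rho\|_\infty$. Since $\|\Delta_j\cR\rho\|_\infty\le C2^{-j\alpha}\|\partial_1\rho\|_\infty$, Proposition~\ref{inertia} gives
\[
\|\nabla u\|_\infty\le Kt^{-1/10}+C(1+Q)\log(e+\|\nabla\rho\|_\infty).
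\]
Together with $\|\nabla\rho(t)\|_\infty\le\|\nabla\rho_0\|_\infty\exp\int_0^t\|\nabla u\|_\infty$, this forces $\int_0^{T^*}Q\,dt=\infty$. For $\alpha=1$ that is impossible, because $Q\le C\|\rho_0\|_\infty$. In general $Q\le C(\|\omega\|_\infty+\|G\|_\infty)$, so the first integral in \eqref{three} diverges. The others diverge because $\|\omega\|_\infty\le2\|\nabla u\|_\infty$ and $\|\omega(t)\|_\infty\le\|\omega_0\|_\infty+\int_0^t\|\partial_1\rho\|_\infty$.
\end{proof}

This completes the proof of Theorem~\ref{local}.

\section{Warming-up: a density with vertical level lines}\label{warm}

From now on $\eps>0$, and we identify $p\in\R$ with the wall point $(p,0)$. The field $v$ is the convolution of the odd extension of $\rho$ with
\[
\Gamma(x)=c_\alpha\big(\partial_1\partial_2|x|^\alpha,\,-\partial_1^2|x|^\alpha\big),
\]
where $-c_\alpha|x|^\alpha$ is the Riesz kernel of $\Lambda^{-2-\alpha}$. Here $c_\alpha>0$, and $c_\alpha\to1/(2\pi)$ as $\alpha\to1$. Write $\bar z=(z_1,-z_2)$. For a bounded function $\vartheta$ on $\HH$ define
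\[
\cK(x,z)=\Gamma(x-z)-\Gamma(x-\bar z),\qquad V[\vartheta](x)=\int_\HH\big(\cK(x,z)-\cK(0,z)\big)\vartheta(z)\,dz .
\]
The integral converges absolutely, and $v-V[\rho]$ is constant in space. The kernel $\Gamma$ is the $x_1$ derivative of a decaying function, so integrating first in $z_1$ shows that
\begin{equation}\label{const}
V[1]=0 .
\end{equation}
This is the cancellation mentioned in the introduction. Denote by $\lambda_\vartheta(p)=-\partial_pV_1[\vartheta](p)$ the rate of compression of the wall produced by $\vartheta$, and put $\kappa=2\alpha c_\alpha$.

\begin{lemma}\label{vertical}
Let $F=F(x_1)$ be Lipschitz and equal to one constant outside a bounded interval. Then
\begin{equation}\label{lamF}
\lambda_F(p)=\kappa\int_\R\frac{\sgn(y-p)}{|y-p|^{\eps}}F'(y)\,dy=\kappa\eps\int_\R\frac{F(y)-F(p)}{|y-p|^{1+\eps}}\,dy .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{const} we may take $F$ compactly supported. On the wall,
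\[
\cK_1(p,z)=\kappa(2-\alpha)(p-z_1)z_2|p-z|^{\alpha-4},\qquad \int_0^\infty\cK_1(p,z)\,dz_2=\kappa\,\frac{\sgn(p-z_1)}{|p-z_1|^{\eps}} .
\]
Differentiating the resulting convolution gives the first formula. Integration by parts gives the second.
\end{proof}

The rest of this section is motivation and is not used in the proofs. If the level lines of $\rho$ stayed vertical and $w$ were absent, the trace of $\rho$ would be transported according to \eqref{lamF}. This is an equation of C\'ordoba-C\'ordoba-Fontelos type, for which blow up is known \cite{CCF,SV}. Let $F$ be even, with sublevel sets $\{F<s\}=(-R(s),R(s))$. For small $\eps$, the level $s$ contributes about $2\kappa R(s)^{-\eps}ds$ to $\lambda_F(p)$ if $R(s)>|p|$, and almost nothing otherwise. This leads to Liouville's equation
\begin{equation}\label{liou}
N=\partial_s\log R,\qquad \partial_tN=2\kappa R^{-\eps},
\end{equation}
which has the collapsing solution $R=(s+\kappa\eps(T-t))^{2/\eps}$.

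In \eqref{liou}, $N$ increases in $t$ and remains decreasing in $s$ if it is so initially. Since $1/N$ is the oscillation of $F$ per logarithmic scale, that oscillation can only grow outwards. The strain coming from scales larger than $R$ is therefore at least $c/\eps$ times the velocity gradient generated at scale $R$. Such a strong strain should straighten the level lines, which makes the approximation consistent. We now prove this for the full system.

\section{The system with the exact Biot-Savart law}

In this section $C,c>0$ and the constants implicit in $\lesssim$, $\asymp$, $O(\cdot)$ are absolute; in particular they do not depend on $\eps$. We assume that $\eps$ is smaller than a suitable absolute constant.

We begin with an analogue of the key lemma of \cite{KS}, which holds at every wall point and needs no symmetry. For $p\in\partial\HH$ and $r>0$ put
\[
[\vartheta]_{p,r}=\Big(\frac1{r^2}\int_{\HH\cap B_r(p)}|\vartheta|^3\Big)^{1/3},\qquad
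S_\vartheta(p,r)=\int_{\HH\setminus B_{2r}(p)}\partial_{x_2}\cK_2(p,z)\vartheta(z)\,dz,
\]
and $S_\vartheta(p,\infty)=0$.

\begin{lemma}\label{hyp}
Let $\vartheta$ be bounded. For $x\in\overline\HH$ with $|x-p|\le r$, and for $r<\tilde r\le\infty$,
\begin{align}
\big|V[\vartheta](x)-V[\vartheta](p)-S_\vartheta(p,r)\,(p-x_1,x_2)\big|&\lesssim r^2\int_r^\infty[\vartheta]_{p,r'}\frac{dr'}{r'^{\,2+\eps}},\label{hyp1}\\
|S_\vartheta(p,r)-S_\vartheta(p,\tilde r)|&\lesssim\int_r^{4\tilde r}[\vartheta]_{p,r'}\frac{dr'}{r'^{\,1+\eps}} .\label{hyp2}
\end{align}
\end{lemma}

\begin{proof}
We have $|\nabla_x^n\cK(x,z)|\lesssim|x-z|^{-1-\eps-n}$ for $n\le2$. By H\"older's inequality, $B_{2r}(p)$ contributes $O(r^{1-\eps}[\vartheta]_{p,2r})$ to $V[\vartheta](x)-V[\vartheta](p)$. Outside this ball, expand $\cK(\cdot,z)$ to first order at $p$. This field is divergence free, with $\cK_1$ even and $\cK_2$ odd in $x_2$. Hence $\nabla_x\cK(p,z)=\partial_{x_2}\cK_2(p,z)\operatorname{diag}(-1,1)$. The remainder is $O(r^2|z-p|^{-3-\eps})$. Summation over dyadic annuli gives both estimates.
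\end{proof}

\textbf{The choice of initial data and parameters.}
Fix $\gamma\in[\eps/2,\eps)$ and $m,L,A>0$. For a small $\ell_0>0$ set
\[
\varrho(a)=(\ell_0^2+a^2)^{1/2},\qquad P(a)=\frac m\gamma\big(\varrho(a)^\gamma-\ell_0^\gamma\big),
\]
so that $P'(a)=ma\varrho(a)^{\gamma-2}$. Writing $f(a)=\rho_0(a,0)-\rho_0(0,0)$, we assume \eqref{size} and
\begin{equation}\label{data}
\|\partial_2\rho_0\|_\infty\le A,\qquad |f'-P'|\le\eps|P'|\ \text{ on }[-L,L],\qquad |f'|\le A\ \text{ elsewhere}.
\end{equation}

\begin{theorem}\label{quant}
If $\ell_0$ is small enough in terms of $\eps,\gamma,m,L,A$, then every datum in $\cX$ satisfying \eqref{size} and \eqref{data} has $T^*\le C\ell_0^{\eps-\gamma}/(\eps m)$.
\end{theorem}

Constants $K$ may depend on $\eps,\gamma,m,L,A$, but not on $\ell_0$. We write $k=k(t)$ for any function of the form $Kt^{-1/10}$.

Let $s_*=(1-\eps)P(L)$. For $0\le s\le s_*$ let $I_s(0)=\{|a|\le L:f(a)\le s\}$. Denote by $I_s(t)$ the image of this wall interval under the flow, by $W(s,t)$ its length, and by $U_s(t)$ the image of the strip $I_s(0)\times(0,\infty)$. Only differences of velocities will be used, so at each time we measure $x_1$ from the particle that started at the origin.

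For small $\ell_0$ we have $I_{s_*}(0)\supset[-2L_*,2L_*]$, with $L_*>0$ independent of $\ell_0$. We work on the time interval $0\le t<\min(T_0,T^*)$. Here $T_0\le1$ is independent of $\ell_0$ and so small that
\begin{equation}\label{T0}
I_{s_*}(t)\supset[-L_*,L_*],\qquad \int_0^{T_0}k\,dt\le\eps
\end{equation}
for each of the finitely many functions $k$ below. The inclusion can be arranged because $\|u\|_\infty\le K$.

Since $f'(0)=0<f''(0)$, the function $\xi=\sgn(a)\sqrt{f(a)}$ is a smooth coordinate on $I_{s_*}(0)$. Let $y(\xi,t)$ be the position of the wall particle labeled $\xi$. Put $J=\partial_\xi y$ and $\lambda(p,t)=-\partial_1u_1(p,t)$, so that
\begin{equation}\label{Jeq}
\partial_t\log J(\xi,t)=-\lambda(y(\xi,t),t).
\end{equation}
Define $F(y(\xi,t),t)=\xi^2$, and $F=s_*$ outside $I_{s_*}(t)$. Guided by \eqref{liou}, we \emph{define} $N$, $R$ and $\ell$ by
\begin{equation}\label{Ndef}
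\begin{gathered}
\partial_tN(s,t)=2\kappa R(s,t)^{-\eps},\qquad N(s,0)=\frac1{\gamma s+m\ell_0^\gamma},\\
R(s,t)=\ell(t)+W(s,t),\qquad \ell(t)=J(0,t)N(0,t)^{-1/2}.
\end{gathered}
\end{equation}
At $s=0$ this is a sublinear ODE, which is solvable as long as the solution is regular. The length $\ell$ will be the width of the parabolic core of $F$. Since $R$ increases in $s$, \emph{$N$ decreases in $s$ and increases in $t$}.

We usually suppress $t$. For $|\xi'|\le|\xi|$ we write
\[
s=\xi^2,\qquad s'=\xi'^2,\qquad D=D(s',s)=\int_{s'}^sN,\qquad\text{and}\qquad \br y=\ell+|y| .
\]

At time zero there is an absolute constant $B$ such that
\begin{equation}\label{init}
\Big|\log\frac{J(\xi)}{J(\xi')}-D\Big|\le\frac D4+B,\qquad\text{and}\qquad \ell(0)\asymp\ell_0 .
\end{equation}
Indeed, let $\zeta=\log(\varrho(a)/\ell_0)$. From $|f-P|\le\eps P$ and $\eps\le2\gamma$ we get
\[
D(0,f(a))=\frac1\gamma\log\Big(1+\frac{\gamma f(a)}{m\ell_0^\gamma}\Big)=\zeta+O(1),
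\]
while
\[
J^2=\frac{4f}{f'^2}\asymp\frac{\varrho^{2-\gamma}}m\cdot\frac{1-e^{-\gamma\zeta}}{\gamma(1-e^{-2\zeta})}\asymp\frac{\ell_0^{2-\gamma}}m\,e^{(2-\gamma)\zeta}\big(1+\min(\zeta,1/\gamma)\big).
\]
These two relations imply \eqref{init}.

\medskip
\textbf{The control conditions.}
Let $\mu=\eps^{1/2}$ and $\sigma=\exp(-\log^2\eps)$. Our goal is to propagate the following five conditions.
\begin{itemize}
\item[(a)] $|\log(J(\xi)/J(\xi'))-D|\le D/2+B+1$ for $|\xi'|\le|\xi|\le\sqrt{s_*}$.
\item[(b)] $N(s')\le2e^DN(s)$ for $0\le s'\le s\le s_*$.
\item[(c)] $\partial_a\Phi_1(a,0)\ge1/2$ for $a\notin I_{s_*}(0)$.
\item[(d)] $|\Phi_1(a,b)-\Phi_1(a,0)|\le\mu\Phi_2(a,b)$ and $\Phi_2(a,b)\ge b/2$ for all $(a,b)\in\HH$.
\item[(e)] $|U_s\cap\{x_2\le h\}|\le\eps^4h^2$ whenever $W(s)\le\sigma h$.
\end{itemize}
Conditions (a) and (b) say that the wall roughly obeys \eqref{liou}. Condition (d) keeps material lines almost vertical, and (e) keeps the rising plume of light fluid thin. In Lemmas~\ref{geom}--\ref{gsmall} and Proposition~\ref{vel} we assume (a)--(e) on $[0,t]$ and state the conclusions at time $t$.

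Define $\delta(r)=1/N(s)$ for $r=R(s)$, and extend $\delta$ continuously by constants to $r\le\ell$ and $r\ge R(s_*)$. Set
\[
E(r)=\delta(r)r^{-\eps},\qquad \Omega(r)=\int_r^\infty E(r')\frac{dr'}{r'} .
\]
These are the expected sizes of the velocity gradient generated at scale $r$ and of the strain from all larger scales. The function $\delta$ is nondecreasing, and $\delta\le1/N(s_*,0)\le K$. Consequently
\begin{equation}\label{key}
E(r)\le\eps\,\Omega(r),\qquad \Omega(r)\le\Omega(r')\le(r/r')^\eps\,\Omega(r)\ \text{ for }r'\le r,\qquad \Omega(L_*)\le K .
\end{equation}
The first inequality is the main source of smallness in the proof.

\begin{lemma}\label{geom}
For $s'\le s$, $r'\le r$ and $\br{y'}\le\br y$,
\begin{gather}
cD-C\le\log\frac{R(s)}{R(s')}\le CD+C,\qquad N(s')\le(Ce^{CD})^\eps N(s),\label{g1}\\
R(F(y))\asymp\min(\br y,R(s_*)),\qquad W(s)\lesssim\min(1,sN(s))^{1/2}R(s),\label{g2}\\
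\delta(r)\lesssim(r/r')^{1/10}\delta(r'),\qquad |F'(y)|\lesssim\delta(\br y)/\br y,\label{g3}\\
s-s'\lesssim\delta(R(s))\Big(1+\log\frac{R(s)}{R(s')}\Big),\qquad |F(y)-F(y')|\lesssim\delta(\br y)\Big(1+\log\frac{\br y}{\br{y'}}\Big).\label{g4}
\end{gather}
Also $|F'(y)|\asymp\delta(|y|)/|y|$ for $C_0\ell\le|y|\le L_*$, where $C_0\ge2$ is absolute.
\end{lemma}

\begin{proof}
By (a) and (b), $J(\xi)\asymp J(\xi')$ and $N(s)\asymp N(s')$ whenever $D\le1$. In particular $J(\xi)\asymp J(-\xi)$, so $|y(\xi)|\asymp W(s)$. This is the first part of \eqref{g2}. Below, $J$ and $N$ stand for $J(\xi)$ and $N(s)$. Note that $|F'(y(\xi))|=2\sqrt s/J$.

If $D(0,s)\le1$, then $sN\le1$ and $W\asymp J(0)\sqrt s\asymp\ell\sqrt{sN}$. Thus $R\asymp\ell$ and $|F'|\lesssim1/(NR)$.

Now let $D(0,s)\ge1$. The levels $s'$ with $D(s',s)\le1$ fill an interval of length $\asymp1/N$. Hence $sN\gtrsim1$ and $W\gtrsim J/(N\sqrt s)$. On the other hand, $D\ge N(s-s')$, so (a) gives $J(\xi')\lesssim Je^{-N(s-s')/2}$. Therefore
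\[
W\lesssim J\int_0^se^{-N(s-s')/2}\frac{ds'}{\sqrt{s'}}\lesssim\frac J{N\sqrt s},\qquad \ell\lesssim\frac{Je^{-Ns/2}}{\sqrt N}\lesssim\frac J{N\sqrt s} .
\]
So in this case $R\asymp J/(N\sqrt s)$, $|F'|\asymp1/(NR)$, and $\partial_s\log R\asymp N$.

The two cases give the rest of \eqref{g2} and the first part of \eqref{g1}. At time zero, $N(s')/N(s)=e^{\gamma D}$. At later times, $\partial_tN(s')/\partial_tN(s)=(R(s)/R(s'))^\eps\le(Ce^{CD})^\eps$. As $D$ increases in time, the second part of \eqref{g1} follows. Together the two parts give $N(s')/N(s)\lesssim(R(s)/R(s'))^{C\eps}$, which proves the first part of \eqref{g3}. We may therefore replace the argument of $\delta$ by a comparable one, and the claims about $F'$ follow. Finally, \eqref{g4} follows from $s-s'\le D/N(s)$, \eqref{g1} and \eqref{g2}.
\end{proof}

The next lemma uses the regularity of the solution to bound the growth of $N$. It will also produce the final contradiction.

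\begin{lemma}\label{dyadic}
For $0<s\le s_*$ we have $sN(s,t)\lesssim1/\eps$. In particular, $F(y)\lesssim\delta(\br y)/\eps$.
\end{lemma}

\begin{proof}
Suppose $sN(s,t)\ge M/\eps$ with $M\ge4$. Since $sN(s,0)\le1/\gamma\le2/\eps$, there is $t'<t$ with $sN(s,t')=M/(2\eps)$. On $[t',t]$ we have $D(s/2,s)\ge M/(4\eps)$. If $M$ is a large enough absolute constant, \eqref{g1} gives $R(s/2)^{-\eps}\ge4R(s)^{-\eps}$ on this interval. Then
\[
\frac s2N(s/2,t)\ge2s\big(N(s,t)-N(s,t')\big)\ge\frac M\eps .
\]
By induction, $2^{-n}sN(2^{-n}s,t)\ge M/\eps$ for all $n$. This is impossible, since $N(\cdot,t)\le N(0,t)<\infty$.
\end{proof}

For $x=\Phi(a,b)$, let $Y(x)=\Phi_1(a,0)$ be the foot of the material line through $x$. By (d), $|Y(x)-x_1|\le\mu x_2$. We decompose the density as
\begin{equation}\label{decomp}
\rho(x)=\rho_0(0,0)+F(x_1)+g(x)+\tilde\rho(x),\qquad g(x)=F(Y(x))-F(x_1).
\end{equation}
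The term $g$ measures the failure of the level lines to be vertical.

\begin{lemma}\label{gsmall}
Let $p\in\partial\HH$, $r>0$ and $h=\br p+r$. Then $[g]_{p,r}\lesssim\eps^{1/8}\delta(h)\,r/h$.
\end{lemma}

\begin{proof}
If $r\le\br p/4$, then \eqref{g3} gives $|g|\lesssim\mu\,\delta(h)r/h$ on $B_r(p)$. Otherwise $r\asymp h$, and it suffices to integrate $|g|^3$ over the box $\{|x_1|\le h,\ 0<x_2\le h\}$.

Where $|x_1|\ge2\mu h$, \eqref{g3} gives $|g|\lesssim\delta(h)\mu h/|x_1|$. This region contributes $O(\mu\,\delta(h)^3h^2)$.

The rest of the box has area $4\mu h^2$. Let $\bar s$ be the largest $s\le s_*$ with $W(s)\le\sigma h$. For $|y|\le2h$ with $y\notin I_{\bar s}$ we have
\[
0\le F(y)-\bar s\lesssim\delta(h)\log(1/\sigma).
\]
This is trivial if $\bar s=s_*$; otherwise $R(\bar s)\ge\sigma h$ and it follows from \eqref{g4}. Hence $|g|\lesssim\delta(h)\log(1/\sigma)$ unless $x_1\in I_{\bar s}$ or $x\in U_{\bar s}$. By (e), these exceptional points occupy area at most $(\sigma+\eps^4)h^2$ in the box. On them $|g|\lesssim\delta(h)/\eps$, by Lemma~\ref{dyadic}. Altogether
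\[
[g]_{p,r}^3\lesssim\big(\mu\log^3(1/\sigma)+\eps\big)\delta(h)^3\lesssim\eps^{3/8}\delta(h)^3. \qedhere
\]
\end{proof}

We can now describe the true velocity.

\begin{proposition}\label{vel}
\emph{(i)} For every $p\in\partial\HH$,
\[
c\,\Omega(\br p)-k\le\lambda(p)\le C\,\Omega(\br p)+k .
\]
\emph{(ii)} Let $p\in\partial\HH$, $r>0$ and $h=\br p+r$. There is a number $S\ge c\,\Omega(h)-k$ such that
\[
|u(x)-u(p)-S\,(p-x_1,x_2)|\le(C\eps\,\Omega(h)+k)\,r\qquad\text{for }x\in\overline\HH,\ |x-p|\le r .
\]
\emph{(iii)} Let $p=y(\xi)$ and $p'=y(\xi')$, with $|\xi'|\le|\xi|$ and $D\le1$. Put $\nu=\min(1,sN(s))$. Then
\[
|\lambda(p')-\lambda(p)-\partial_tD|\le C\eps^{1/8}\nu^{1/4}\,\partial_t\log N(s)+k .
\]
\end{proposition}

\begin{proof}
We first dispose of $\tilde\rho$ and $w$. For $x=\Phi(a,b)$ we have $\tilde\rho(x)-\tilde\rho(Y(x),0)=\rho_0(a,b)-\rho_0(a,0)$, which is at most $2Ax_2$ in absolute value by (d). The trace of $\tilde\rho$ vanishes on $I_{s_*}$, and it is $K$-Lipschitz by (c) and \eqref{data}. Hence $|\tilde\rho(x)-\tilde\rho(p)|\le K\min(1,|x-p|)$ for every wall point $p$. Apply \eqref{const} and Lemma~\ref{hyp} to $\tilde\rho-\tilde\rho(p)$, and Proposition~\ref{inertia} to $w$. We obtain
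\begin{equation}\label{split}
u=V[F]+V[g]+\tilde u,\qquad |\tilde u(x)-\tilde u(p)|\le k|x-p|\quad\text{for }x\in\overline\HH,\ p\in\partial\HH .
\end{equation}
By Lemmas~\ref{hyp} and \ref{gsmall}, $\lambda_g(p)$ exists and equals $\lim_{r\to0}S_g(p,r)$. Thus $|\lambda-\lambda_F-\lambda_g|\le k$.

(i) By \eqref{hyp2}, Lemma~\ref{gsmall} and \eqref{key}, $|\lambda_g(p)|\lesssim\eps^{1/8}\Omega(\br p)$. For $\lambda_F$ use the second formula in \eqref{lamF}, and put $r_1=C_0\br p$. By \eqref{g3} and \eqref{g4}, the region $|y|\le r_1$ contributes $O(\eps E(r_1))$. In the regions $\pm y>r_1$, replacing $F(p)$ by $F(\pm r_1)$ costs $O(E(r_1))$. The remaining integrand is nonnegative, and its integral is comparable to
\[
\sum_\pm\eps\int_{r_1}^\infty\frac{F(\pm y)-F(\pm r_1)}{y^{1+\eps}}\,dy=\int_{|y|>r_1}\frac{|F'(y)|}{|y|^\eps}\,dy .
\]
By Lemma~\ref{geom}, this lies between $c(\Omega(r_1)-\Omega(L_*))$ and $C\,\Omega(r_1)$. Now \eqref{key} gives (i) for small $\eps$.

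(ii) Choose $\bar p\in\{p-r,p+r\}$ with $\br{\bar p}=h$, and let $\vartheta=F-F(\bar p)+g$. Then
\[
[\vartheta]_{p,r'}\lesssim\delta(h)(r'/h)^{1/2}\qquad\text{for all }r'\ge r .
\]
For $g$ this follows from Lemma~\ref{gsmall}. For $F-F(\bar p)$ it follows from \eqref{g3} when $r'\le\br p/2$, and from \eqref{g3} and \eqref{g4} otherwise. So \eqref{const}, \eqref{hyp1} and \eqref{split} give the required expansion, with $S=S_\vartheta(p,r)$ and error $(CE(h)+k)r\le(C\eps\,\Omega(h)+k)r$. Taking $x=(p+r,0)$, we see that $S$ is within $C\eps\,\Omega(h)+k$ of the mean of $\lambda$ over $[p,p+r]$. By (i), that mean is at least $c\,\Omega(h)-k$.

(iii) Write $R=R(s)$ and $d=|p-p'|$. By Lemma~\ref{geom}, $\br p\asymp\br{p'}\asymp R(s')\asymp R$ and $d\le W(s)\lesssim\nu^{1/2}R$. By \eqref{Ndef}, $2\kappa E(R)=\partial_t\log N(s)$.

Lemma~\ref{gsmall} gives $[g]_{p,r'}+[g]_{p',r'}\lesssim\eps^{1/8}\delta(R)(r'/R)^{3/4}$ for all $r'>0$. Apply Lemma~\ref{hyp} at $p$ and at $p'$ with radius $d$. It shows that both $\lambda_g(p)$ and $\lambda_g(p')$ are within $C\eps^{1/8}\delta(R)R^{-3/4}d^{3/4-\eps}$ of the difference quotient of $-V_1[g]$ between these points. Hence
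\begin{equation}\label{lamg}
|\lambda_g(p)-\lambda_g(p')|\lesssim\eps^{1/8}E(R)(d/R)^{1/2}.
\end{equation}

For $\lambda_F$, put $r=\frac14\min(\br p,\br{p'})$ and $\psi(y)=\eps\max(|y|,r)^{-1-\eps}$, so that $\int\psi=2(1+\eps)r^{-\eps}$. By \eqref{lamF},
\[
\frac{\lambda_F(p)}\kappa=-2(1+\eps)r^{-\eps}F(p)+(\psi*F)(p)+\int_{-r}^r\Big(\frac\eps{|y|^{1+\eps}}-\psi(y)\Big)\big(F(p+y)-F(p)\big)dy,
\]
and likewise at $p'$. We compare the three terms at $p'$ and $p$.

The first terms contribute $2\kappa(1+\eps)r^{-\eps}(s-s')$ to $\lambda_F(p')-\lambda_F(p)$. We have $\partial_tD=2\kappa\int_{s'}^sR(\cdot)^{-\eps}$, where $R(\cdot)\asymp r$. So this contribution differs from $\partial_tD$ by $O(\eps R^{-\eps}(s-s'))$. Since $s-s'\le\min(s,1/N(s))=\nu\delta(R)$, the error is $O(\eps\nu E(R))$.

For $\tilde p$ between $p$ and $p'$, \eqref{g3} and \eqref{g4} give
\[
|(\psi*F)'(\tilde p)|\lesssim\eps\int_\R\frac{|F(y)-F(p)|}{(R+|y|)^{2+\eps}}\,dy\lesssim\eps\frac{E(R)}R .
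\]
So the second terms differ by $O(\eps E(R)d/R)$.

For $|y|\le r$, \eqref{g3} gives
\[
|F(p+y)-F(p)-F(p'+y)+F(p')|\lesssim\frac{\delta(R)}R\min(|y|,d)\le\frac{\delta(R)}R(|y|d)^{1/2}.
\]
So the third terms differ by $O(\eps E(R)(d/R)^{1/2})$. Together with \eqref{lamg} and $d/R\lesssim\nu^{1/2}$, these bounds prove (iii).
\end{proof}

\begin{proposition}\label{boot}
Conditions \emph{(a)--(e)} hold for $0\le t<\min(T_0,T^*)$.
\end{proposition}

\begin{proof}
Consider the following stronger conditions: (a) with right side $3D/8+B+1/8$; (b) with $3/2$ in place of $2$; (c) with $2/3$ in place of $1/2$; (d) with $\mu/2$ and $2b/3$; and (e) with $\eps^5$. They hold at time zero, by \eqref{init} and the definitions.

If the stronger conditions hold at some time, then (a)--(e) hold for a short time afterwards, uniformly on compact subintervals of $[0,T^*)$. Indeed, in a short time $\Delta t$ the quantities $J$ and $N$, the heights of particles, and the vectors joining two particles undergo relative changes of at most a constant times $\Delta t$. For (e), use the stronger condition with $2h$ in place of $h$. It therefore suffices to show that (a)--(e) on $[0,t]$ imply the stronger conditions at time $t$.

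\emph{Condition} (a). Suppose first that $D\le1$ at time $t$, and hence at all earlier times. By \eqref{Jeq}, Proposition~\ref{vel}(iii), \eqref{T0} and Lemma~\ref{dyadic}, the change of $\log(J(\xi)/J(\xi'))-D$ over $[0,t]$ is at most
\[
C\eps^{1/8}\int_0^{C/\eps}\min(1,n)^{1/4}\frac{dn}n+\eps\lesssim\eps^{1/8}\log\frac1\eps
\]
in absolute value; here we substituted $n=sN(s,\cdot)$. For small $\eps$ this is less than $1/8$. A general pair $\xi',\xi$ can be joined by at most $D+1$ such steps. Adding \eqref{init}, and recalling that $D$ increases in time, we get the bound $D/4+B+(D+1)/8$.

\emph{Condition} (b). The stronger form follows from \eqref{g1} for small $\eps$.

\emph{Condition} (c). A wall particle outside $I_{s_*}$ has $|p|\ge L_*$. So $|\lambda(p)|\le k$ by Proposition~\ref{vel}(i) and \eqref{key}, and $\partial_a\Phi_1(a,0)\ge e^{-\eps}$.

\emph{Condition} (d). Let $x=\Phi(a,b)$, $p=\Phi(a,0)$ and $q=(x_1-p)/x_2$. Apply Proposition~\ref{vel}(ii) with $r=2x_2$, and write $\Omega=\Omega(\br p+2x_2)$. For small $\eps$ we get
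\begin{equation}\label{rise}
\frac d{dt}\log x_2\ge c\,\Omega-k,\qquad \frac d{dt}|q|\le(C\eps-c|q|)\,\Omega+k .
\end{equation}
Since $q(0)=0$, it follows that $|q|\le C\eps\le\mu/2$. Also $x_2(\tau)\le\frac32x_2(t)$ for all $\tau\le t$.

\emph{Condition} (e). Fix $s$ and $h$, write $W(\tau)=W(s,\tau)$, and suppose $W(t)\le\sigma h$. Consider the particles that lie in $U_s\cap\{x_2\le h\}$ at time $t$. They occupy the same area at all times, and they were below height $2h$ at all earlier times. If $W(0)\le\sqrt\sigma h$, this area is at most $2\sqrt\sigma h^2\le\eps^5h^2$.

Otherwise there are times $t_1<t_2\le t$ with $W(t_1)=\sqrt\sigma h$, $W(t_2)=\sigma h$, and $W\ge\sigma h$ on $[t_1,t_2]$. On this interval each of our particles has $\br p+2x_2\le5R(s)/\sigma$. Since $(5/\sigma)^\eps\le2$, \eqref{key} and \eqref{rise} give
\[
\frac d{d\tau}\log x_2\ge c\,\Omega(R(s))-k .
\]
On the other hand, $-\frac d{d\tau}\log W$ is the mean of $\lambda$ over $I_s$. On $I_s$ we have $\Omega(\br y)\le(R(s)/\br y)^\eps\,\Omega(R(s))$, and the first factor has bounded mean. So Proposition~\ref{vel}(i) gives
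\[
-\frac d{d\tau}\log W\le C\,\Omega(R(s))+k .
\]
Comparing the two inequalities and integrating over $[t_1,t_2]$, we find $x_2(t_1)\le h_1:=C\sigma^ch$. By (d) at time $t_1$, the area is at most $h_1(\sqrt\sigma h+2\mu h_1)$. This is less than $\eps^5h^2$, because $\sigma^c$ is smaller than any fixed power of $\eps$ as $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quant}]
Let $s_0=m\ell_0^\gamma$, which is less than $s_*$ for small $\ell_0$. At time zero $D(0,s_0)\le1$, so $R(s_0,0)\asymp\ell_0$. Let $t<\min(T_0,T^*)$. Propositions~\ref{boot} and \ref{vel}(i) give $\lambda\ge-k$, and so $J(\xi,t)\le2J(\xi,0)$. As $N(0,t)$ increases, $R(s_0,t)\le2R(s_0,0)\lesssim\ell_0$. Now \eqref{Ndef} and Lemma~\ref{dyadic} yield
\[
m\ell_0^{\gamma-\eps}\,t\lesssim s_0N(s_0,t)\lesssim1/\eps .
\]
Thus $\min(T_0,T^*)\le C\ell_0^{\eps-\gamma}/(\eps m)$. Since $\gamma<\eps$ and $T_0$ does not depend on $\ell_0$, the right side is less than $T_0$ for small $\ell_0$.
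\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $\alpha_0$ so that every $\eps<1-\alpha_0$ meets the absolute smallness conditions above. Increasing $\gamma$ if necessary, we may assume $\eps/2\le\gamma<\eps$. Let $\chi\in C_c^\infty(\overline\HH)$ equal $1$ on the unit half-disk, and set $\phi(x)=\chi(x)P(x_1)$. Uniformly in $\ell_0\le1$,
\[
\|\phi\|_{C^\gamma}+\|\phi\|_{W^{1,1}}+\|\partial_2\phi\|_\infty\lesssim m/\gamma .
\]
Fix $m$ so small that $\|\phi\|_{C^\gamma}<\eta$.

Let $\|(\omega_0,\rho_0)\|_\cX\le A$ and $f_0=\rho_0(\cdot,0)$. On $[-1,1]$ the trace of $\rho_0+\phi$ is $f_0+P$. We have $|P'(a)|\ge\frac m2|a|\ell_0^{\gamma-2}$ for $|a|\le\ell_0$. So for small $\ell_0$, the function $f_0'+P'$ vanishes at some $a_0$ with $|a_0|\le2A\ell_0^{2-\gamma}/m\le\ell_0$. For $|a|\le1/2$,
\[
(f_0+P)'(a_0+a)-P'(a)=f_0'(a_0+a)-f_0'(a_0)+\int_0^a\!\!\int_0^{a_0}P'''(b+b')\,db'\,db .
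\]
Since $|P'''|\lesssim m\varrho^{\gamma-3}$, the right side is $O(A|a|/\varrho(a))$. On the other hand, $\eps|P'(a)|=\eps m\varrho(a)^{\gamma-1}|a|/\varrho(a)$. Choose $L\le1/2$ so small that $\eps m(2L)^{\gamma-1}$ exceeds a large multiple of $A$, and take $\ell_0\le L$.

After a horizontal translation by $a_0$, the datum $(\omega_0,\rho_0+\phi)$ then satisfies \eqref{size} and \eqref{data}, with $A$ replaced by a constant that depends neither on $\ell_0$ nor on $(\omega_0,\rho_0)$. For small $\ell_0$, Theorem~\ref{quant} gives $T^*<\eta$, and Proposition~\ref{BKM} gives \eqref{three}.
\end{proof}

\end{document}
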